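\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, hyperref}
\usepackage[letterpaper]{geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ai}{Ai}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ri}{\mathrm{i}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem*{thm1}{Theorem}

\title{Edge Statistics for Lozenge Tilings of Polygons Through Sign Changes}
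\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Aggarwal and Huang that uniformly random lozenge tilings of a simply connected polygon converge to the Airy line ensemble at regular points of the arctic boundary. The main step is a concentration estimate for the height function. We obtain it by counting sign changes of real solutions to Pascal's rule, which shows that the phase of a suitable complex solution is a barrier for the random height function. Such solutions are only needed locally, where they are single contour integrals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A uniformly random lozenge tiling of a large polygon separates into frozen and liquid regions, along an algebraic curve called the arctic boundary \cite{CLP,KO,ADPZ}. The tiling can be viewed as a family of non-intersecting walks. Those nearest to the arctic boundary are expected to converge to the Airy line ensemble of \cite{PS,CH}. This was first shown for domains with explicit correlation kernels, such as hexagons and trapezoids \cite{BKMM,Pet,DM,DNV}. Aggarwal and Huang \cite{AH} then proved it for general polygons. Their result reads informally as follows.

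\begin{thm1}[Theorem \ref{main} below]
Suppose that the arctic boundary of a simply connected polygon has only generic singularities. Near any of its points other than a cusp or tangency location, the rescaled walks of a uniformly random tiling converge to the Airy line ensemble.
\end{thm1}

The difficulty is to show that, on a polygon of size $n$, the height function stays within $n^{\delta}$ of its limit shape. The known proof of this occupies two papers. In \cite{H1}, Huang treats strips with at most one cusp, by approximating the tiling with drifted walks and analyzing these through dynamical loop equations. In \cite{AH}, the polygon is covered by such strips, which are resampled in turn. Tilted limit shapes control the resulting Markov chain, and its mixing time is bounded by censoring. More recently, Huang \cite{H2} obtained Gaussian free field fluctuations by constructing an approximate inverse Kasteleyn matrix, patched together from double contour integrals over the whole polygon.

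The proof given here uses no loop equations, dynamics or inverse Kasteleyn matrix, and no result proved in \cite{AH,H1,H2}. Its inputs on tilings are monotonicity, the known description of the limit shape, and the case of the hexagon. It also dispenses with one hypothesis of \cite{AH}, on the alignment of cusps. Our intermediate concentration estimate is weaker than theirs, since it holds with probability $1 - o(1)$ and away from cusps and tangency locations, but it suffices for the full theorem.

Let us outline the argument. Consider a complex solution $\phi$ of Pascal's rule $\phi(x, t+1) = \phi(x,t) + \phi(x-1,t)$ whose phase $\Theta = \pi^{-1} \arg \phi$ increases in $x$. We show that a random height function lying below $\Theta$ on the boundary of a domain lies nearly below $\Theta$ inside. The generating polynomial of the height at a point $v$ is a determinant, so each of its roots yields a solution $\psi$ of Pascal's rule with a monodromy around $v$. Counting sign changes shows that the roots are negative, and that they are indexed by the number of sign changes of $\psi$ to the left of $v$. Writing $\psi = \Im (W \phi)$ defines an orientation-preserving map $W$ that omits $0$. An estimate of the area covered by $\log W$ then shows that a root is very large if its index exceeds $\Theta(v)$ by a power of $\log n$.

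Next, near each point of the closed liquid region we produce such a $\phi$, whose phase is the limit shape plus a small harmonic function. Regular edge points, cusps and tangency locations are treated together, through the argument principle and the maximum principle. Finally, we add a strictly concave weight and a large constant to the limit shape, and use the local comparisons to lower the constant one unit at a time.

Several of these ideas have precedents. The final comparison with hexagons is that of \cite{AH}, as is the use of perturbed limit shapes as barriers. Local comparisons through monotonicity appear in \cite{LT,Agg}, the harmonic description of limit shapes is from \cite{KO,KP}, and lowering a barrier is the sliding method of \cite{BN}. The sign counting follows the oscillation theory of \cite{GK}. The map $W$ is a discrete Pr\"ufer variable, and is a discrete holomorphic function of the kind studied in \cite{DN,CLR}. Complex solutions adapted to a curved limit shape were used in the bulk in \cite{Ken,Las}. The action in our integrals is the usual one \cite{Pet,H2}, and our use of a boundary maximum is Jack's lemma \cite{Jack}.

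Section \ref{Results} states the theorem, and Section \ref{Edge} deduces it from two concentration estimates. The first of these is proved in Section \ref{Frozen}. Section \ref{Compare} contains the comparison with phases, and Section \ref{Slide} uses it to prove the second. The functions $\phi$ are constructed in Section \ref{Exist}.

\subsection*{Notation}
We write $\mathbb{H}$ for the open upper half-plane. Constants $c, C > 0$ do not depend on $n$ and may change between lines. An event holds \emph{with high probability} if its probability is $1 - o(1)$. For a curve $x = \gamma(t)$, we write $n \gamma$ for its dilation $x = n \gamma(t/n)$. We omit integer parts when they have no effect.

\section{Results}
\label{Results}

\subsection{Height Functions and Bernoulli Walks}

The triangular lattice has vertex set $\mathbb{Z}^2$ and edges in the directions $(1,0)$, $(0,-1)$ and $(1,1)$. A \emph{height function} is an integer-valued function whose increments in these three directions lie in $\{0,1\}$. We extend it linearly to the faces.

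Fix a simply connected open polygon $\fP$ with sides in the lattice directions. Let $n$ tend to $\infty$ through integers for which $\mathsf{P} = n \overline{\fP}$ is a tileable lattice polygon. Its lozenge tilings correspond to the height functions with certain boundary values, which are constant on vertical and diagonal sides and have slope $1$ on horizontal sides. We normalize them to vanish at a fixed corner. Let $\sH$ be a uniformly random such height function, and set $H_n(u) = n^{-1} \sH(nu)$.

We write $\sx_j(t) = x$ if $\sH(x,t) = j - 1$ and $\sH(x+1,t) = j$. Locally, the $\sx_j$ are non-intersecting \emph{Bernoulli walks}, meaning that their steps lie in $\{0,1\}$. Given the rest of the tiling, the heights on a subdomain are uniformly distributed, and so are consecutive walks on a time interval. We use this Gibbs property together with the following lemma.

\begin{lem}[{\cite[Lemma 18]{CEP}}]
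\label{monotone}
A uniformly random height function is stochastically increasing in its boundary values. Equivalently, uniformly random non-intersecting Bernoulli walks move stochastically to the right when their endpoints, or their left and right barriers, are moved to the right.
\end{lem}

The model is invariant under the maps sending $H(x,t)$ to
\begin{equation}
\label{symmetry}
-H(-x,-t), \qquad -H(t-x,t), \qquad x - H(x, x-t).
\end{equation}
We call the first the \emph{half-turn}. The other two generate all permutations of the three \emph{frozen slopes} $(0,0)$, $(1,0)$ and $(1,-1)$.

\subsection{Limit Shapes and Arctic Boundaries}

By \cite{CKP}, $H_n$ converges uniformly in probability to a deterministic limit shape $H^*$. The \emph{liquid region} is the set where $\nabla H^*$ lies in the open triangle spanned by the frozen slopes. Its boundary $\mathfrak{A}$ is the \emph{arctic boundary}, an algebraic curve whose only singularities are cusps and tacnodes \cite{KO,ADPZ}. A \emph{tangency location} is a point of $\mathfrak{A}$ whose tangent has a lattice direction.

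\begin{assumption}
\label{generic}
The curve $\mathfrak{A}$ has no tacnodes, and none of its cusps is a tangency location. Every point of $\mathfrak{A}$ other than a tangency location lies in $\fP$, and $\nabla H^*$ is continuous there.
\end{assumption}

This is \cite[Assumption 2.8]{AH} without its third condition. We call cusps and tangency locations \emph{special}, and the other points of $\mathfrak{A}$ \emph{regular}. A \emph{facet} is a connected open set on which $H^*$ is affine with a frozen slope.

\subsection{Edge Statistics Results}

The \emph{Airy line ensemble} $\mathcal{A}_1 > \mathcal{A}_2 > \cdots$ is the family of random continuous curves forming the determinantal process with the extended Airy kernel \cite{PS,CH}. At $(s,x;t,x')$ this kernel is $\int_0^{\infty} e^{r(t-s)} \Ai(x+r) \Ai(x'+r) \, dr$ if $s \ge t$, and is minus the same integral over $(-\infty,0)$ if $s < t$.

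\begin{thm}
\label{main}
Adopt Assumption \ref{generic}. Let $(x_0,t_0) \in \mathfrak{A}$ be regular, with $\nabla H^*(x_0 + \varepsilon, t_0) = (0,0)$ for small $\varepsilon > 0$. Write $\mathfrak{A}$ near this point as $x = x_0 + \mathfrak{l}(t-t_0) + \mathfrak{q}(t-t_0)^2 + \cO(|t-t_0|^3)$, and set
\[
\mathfrak{s} = \frac{\mathfrak{l}^{2/3}(1-\mathfrak{l})^{2/3}}{4^{1/3} |\mathfrak{q}|^{1/3}}, \qquad \mathfrak{r} = \frac{\mathfrak{l}^{1/3}(1-\mathfrak{l})^{1/3}}{2^{1/3} |\mathfrak{q}|^{2/3}}, \qquad K = n H^*(x_0,t_0).
\]
Then $K$ is an integer for large $n$, and the curves
\[
\mathsf{X}_i(t) = \mathfrak{s}^{-1} n^{-1/3} \big( \sx_{K-i+1}(n t_0 + \mathfrak{r} n^{2/3} t) - n x_0 - \mathfrak{l} \mathfrak{r} n^{2/3} t \big)
\]
converge jointly in law to $\mathcal{A}_i(t) - t^2$, uniformly on compact subsets of $\mathbb{Z}_{>0} \times \mathbb{R}$.
\end{thm}

This is \cite[Theorem 2.10]{AH}; we have included the factor $\mathfrak{r}$ that the time change produces in the linear term. All other regular points reduce to this case by \eqref{symmetry}.

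\section{Convergence of Edge Statistics}
\label{Edge}

In this section we recall the facts we need about limit shapes and hexagons. We then state two concentration estimates and deduce Theorem \ref{main} from them.

\subsection{Complex Slopes}
\label{Slopes}

Fix a component $\fL$ of the liquid region. The \emph{complex slope} $z : \fL \to \mathbb{H}$ is defined by $\arg z = \pi \partial_x H^*$ and $\arg(1 + z^{-1}) = \pi \partial_t H^*$. It is the reciprocal of the one in \cite{AH}. Set
\[
y = \Im z, \qquad w = x - \frac{t}{1+z}.
\]
The first three statements below are from \cite{KO,ADPZ}, and the fourth is \cite[Theorem 4.2]{DS}.

\begin{prop}
\label{shape}
Under Assumption \ref{generic}, the following statements hold.
\begin{enumerate}
\item The form $\log z \, dx + \log(1 + z^{-1}) \, dt$ is closed on $\fL$ (the complex Burgers equation). Off the liquid region, $\nabla H^*$ is almost everywhere a frozen slope.
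\item There is a homeomorphism $\zeta$ from $\overline{\fL}$ to the closed unit disk, real analytic on $\fL$, such that $z$ and $w$ are rational functions of $\zeta$ with values in $\mathbb{R} \cup \{\infty\}$ on the circle. Near each point of the circle, $z$ is a local coordinate.
\item If $u = (x,t) \in \partial \fL$ and $z(u) \ne -1, \infty$, then $\xi = z(u)$ is a root of $x - t/(1+\xi) = w(\xi)$. It is triple at a cusp and double otherwise. The tangent at $u$ has $dx/dt = 1/(1+z(u))$. Cusps point into $\fL$, and elsewhere $\fL$ is locally strictly convex.
\item For any $h_0$, an arc in $\fP$ that bounds the interior of $\{H^* = h_0\}$ on the right is the graph $x = a(t)$ of a convex function.
\end{enumerate}
\end{prop}

By (1) and Assumption \ref{generic}, the complement of $\overline{\fL}$ near a regular point or cusp is a facet. We denote by $P$ the affine function equal to $H^*$ on it. Its slope is $(0,0)$ exactly when $z > 0$ at that point. The symmetries \eqref{symmetry} send $z$ to $z$, $1/\overline{z}$ and $-1-\overline{z}$. So we may always arrange that $z > 0$ at a given regular point or cusp. At a tangency location we may arrange that $z = 0$, with $z > 0$ on whichever adjacent arc we choose.

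Near a regular point with $z > 0$, write $\mathfrak{A}$ as $x = \gamma(t)$ and set $d = |x - \gamma(t)|$. Expanding the equation in (3) at its double root, and then integrating $\partial_x H^*$, gives on the liquid side
\begin{equation}
\label{sqrt}
\frac{1}{1+z} = \gamma' - \ri \sqrt{2 |\gamma''| d} + \cO(d), \qquad |H^* - P| = \frac{2 \sqrt{2 |\gamma''|}}{3 \pi \gamma' (1-\gamma')} d^{3/2} + \cO(d^2).
\end{equation}
In particular, $y \asymp d^{1/2}$ and $|H^* - P| \asymp y^3$.

Now let $u_* \in \partial \fL$ satisfy $z_* = z(u_*) \in [0,\infty)$. For $u = (x,t)$ near $u_*$ and $\xi \in \overline{\mathbb{H}}$ near $z_*$, define the action
\begin{equation}
\label{action}
S(\xi;u) = (x-t) \log \xi + t \log(1+\xi) - \int^{\xi} \frac{w(r)}{r} dr, \quad \text{so that} \quad \xi S'(\xi;u) = x - \frac{t}{1+\xi} - w(\xi).
\end{equation}
For $u \in \fL$, the point $z(u)$ is critical for $S$, so we may choose the constant of integration to make $\Im S(z(u);u) = \pi H^*(u)$. A nonreal critical point determines $u$, so for $u \notin \fL$ all critical points near $z_*$ are real. For real $\xi \ne 0$ we have $\Im S(\xi;u) = \pi P(u)$, where $P$ belongs to the arc on which $z$ has the sign of $\xi$. By (3),
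\begin{equation}
\label{order}
S'(\xi;u_*) = c_* (\xi - z_*)^k \big( 1 + \cO(\xi - z_*) \big), \qquad c_* \in \mathbb{R} \setminus \{0\},
\end{equation}
where $k = 1$ at a tangency location, $k = 2$ at a regular point, and $k = 3$ at a cusp.

Call a regular point \emph{high} if $H^* > P$ on its liquid side, and \emph{low} otherwise. Near it we have $\pi(H^* - P) \sim S''' y^3/3$, so it is high exactly when $S''' > 0$. At an arctic point $u$ near a special point $u_*$, the sign of $S'''(z(u);u)$ is that of $c_* (z(u) - z_*)$. Hence each special point has a high side and a low side, and the high one is where $c_* (z - z_*) > 0$.

\subsection{Hexagons and Concentration Estimates}

For hexagons, the correlation kernel converges to the extended Airy kernel by \cite{Pet,DM}, the extreme walk is tight by \cite{BKMM}, and uniform convergence then follows from \cite{DNV}. This gives the following known result, which is also the starting point of \cite{AH}.

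\begin{prop}
\label{hexagon}
Theorem \ref{main} holds if $\fP$ is a convex hexagon, in which case $\mathfrak{A}$ is the inscribed ellipse \cite{CLP}.
\end{prop}

The next two statements are proved in Sections \ref{Frozen} and \ref{Slide}, respectively. The \emph{horns} at a tangency location are the two open regions between $\partial \fL$ and its tangent line, within a small fixed neighborhood.

\begin{prop}
\label{frozen}
The following two statements hold.
\begin{enumerate}
\item On any fixed compact subset of a facet, $H_n = H^*$ with high probability.
\item At a tangency location, each horn is a facet. With high probability, $H_n = H^*$ on a fixed segment of the tangent line around that location.
\end{enumerate}
\end{prop}

Since height functions are monotone, it follows for any $\varepsilon > 0$ that, with high probability, $H_n = H^*$ at all points of the horns at distance at least $\varepsilon$ from $\fL$.

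\begin{thm}
\label{concentration}
Fix $\delta > 0$ and a compact set $\mathfrak{K} \subset \overline{\fL}$ containing no special point. With high probability, $|\sH(nu) - n H^*(u)| \le n^{\delta}$ for all $u \in \mathfrak{K}$.
\end{thm}

\subsection{Proof of Theorem \ref{main}}

Write $\mathfrak{A}$ near $(x_0,t_0)$ as $x = \gamma(t)$. The liquid region is on its left, so $0 < \mathfrak{l} < 1$ and $\mathfrak{q} < 0$. Proposition \ref{frozen} shows that $K \in \mathbb{Z}$. Set $\delta = 1/1000$. We first rule out walks that stray from the arctic boundary.

\begin{lem}
\label{top}
For small fixed $\tau > 0$, with high probability $\sx_K \le n \gamma + n^{1/3 + 2\delta}$ at all times within $n \tau$ of $n t_0$.
\end{lem}

\begin{proof}
On $|t - t_0| \le 3\tau$, the function $\gamma_1(t) = \gamma(t) + (|t - t_0| - \tau)_+^3$ is uniformly concave, with slope in $(0,1)$. Let $d_j$ be the least nonnegative integer with $\sx_j \le n \gamma_1 + d_j$ on the dilation of this interval. By Theorem \ref{concentration}, we may assume that $d_j = 0$ for $j = K - \lceil n^{\delta} \rceil - 1$. By Proposition \ref{frozen}, we may assume that $\sx_K < n \gamma_1$ when $|t - t_0| \ge 2\tau$. It suffices to show that $d_j \le d_{j-1} + n^{1/3} \log^3 n$ for each remaining $j \le K$.

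If this fails, then there are an integer $d$ and a time $s$ with three properties. Let $I$ be the interval of radius $n^{2/3} \log n$ around $s$. First, $\sx_{j-1} \le n \gamma_1 + d - n^{1/3} \log^3 n$ on $I$. Second, $\sx_j \le n \gamma_1 + d$ at the ends of $I$. Third, $\sx_j > n \gamma_1 + d - 1$ at $s$.

Given the first two, Lemma \ref{monotone} bounds $\sx_j$ above by a Bernoulli bridge with ends on $n \gamma_1 + d$, conditioned to stay to the right of $n \gamma_1 + d - n^{1/3} \log^3 n$. Its chord is within $C n^{1/3} \log^2 n$ of $n \gamma_1 + d$, and is at least $c n^{1/3} \log^2 n$ to the left of this curve at $s$. By Hoeffding's inequality, the unconditioned bridge stays within $n^{1/3} \log^{7/4} n$ of its chord, except with probability $e^{-\log^2 n}$. So the third property has conditional probability at most $2 e^{-\log^2 n}$. A union bound over $j$, $d$ and $s$ completes the proof.
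\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Set $m = n^{10\delta}$ and $T = n^{2/3 + 20\delta}$, and let $p(s) = n x_0 + \mathfrak{l} s + \mathfrak{q} s^2/n$. By Theorem \ref{concentration}, \eqref{sqrt} and Lemma \ref{top}, with high probability we have for $|s| \le T$ and $0 \le j \le m$ that
\begin{equation}
\label{locations}
\begin{aligned}
\sx_{K-m}(n t_0 + s) & = p(s) - \mathfrak{s} n^{1/3} (3 \pi m/2)^{2/3} + \cO(n^{1/3 - 2\delta}), \\
\sx_{K-j}(n t_0 + s) & = p(s) + \cO(n^{1/3 + 7\delta}).
\end{aligned}
\end{equation}

The ellipse inscribed in a regular hexagon has a point with $dx/dt = \mathfrak{l}$ and with a facet of slope $(0,0)$ on its right. Choose two such hexagons, with integer sides, whose quadratic coefficients at this point are $(1 \mp n^{-20\delta} + \cO(n^{-1})) \mathfrak{q}/n$. Translate them so that this point is $(n x_0 \pm n^{1/3-\delta}, n t_0) + \cO(1)$. Label their random walks $\sx_j^{\pm}$ so that the rightmost has label $K$. These satisfy \eqref{locations} with their own parabolas, and with $\mathfrak{s}$ multiplied by $1 + \cO(n^{-20\delta})$.

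Consequently, with high probability $\sx_{K-m}^- \le \sx_{K-m} \le \sx_{K-m}^+$ for $|s| \le T$. At $s = \pm T$ the three parabolas are separated by at least $c n^{1/3 + 20\delta}$, so there $\sx_{K-j}^- \le \sx_{K-j} \le \sx_{K-j}^+$ for all $j < m$. By Proposition \ref{frozen}, no obstacle lies within distance $cn$ to the right of these walks. Lemma \ref{monotone} therefore couples the three families of $m$ walks so that, with high probability, they are ordered for all $|s| \le T$. Under the scaling of the theorem, both outer families converge to $(\mathcal{A}_i(t) - t^2)$ by Proposition \ref{hexagon}. Hence so does the middle one.
\end{proof}

\section{Frozen Regions}
\label{Frozen}

In this section we prove Proposition \ref{frozen}. The idea is that a walk entering a facet from the right must be concave, while the right boundary of the facet is convex.

\begin{lem}
\label{bundle}
Fix $s_1 < s_2$, a line $x = \ell(t)$ of rational slope in $(0,1)$, and $\varepsilon > 0$. There exists $\varepsilon' > 0$ with the following property. Consider at most $\varepsilon' n$ uniformly random non-intersecting Bernoulli walks on $[n s_1, n s_2]$, with any left barrier, whose endpoints and right barrier lie to the right of $n(\ell + 2\varepsilon)$. Then they stay to the right of $n \ell$ with high probability, uniformly in these data.
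\end{lem}

\begin{proof}
By Proposition \ref{hexagon}, the two extreme walks of a hexagon follow its ellipse between the tangency points, and so follow its sides elsewhere. As the horizontal sides shrink, the ellipse collapses to the segment joining them. So there is a hexagon spanning $[n s_1, n s_2]$, with more than $\varepsilon' n$ walks, all of which lie between $n \ell$ and $n(\ell + 2\varepsilon)$ with high probability. Compare the given walks with its leftmost ones by Lemma \ref{monotone}.
\end{proof}

\begin{lem}
\label{lens}
Fix $h_0 \in \mathbb{R}$ and a tiling. Each component of the interior of $\{H^* \le h_0 < H_n\}$ is a \emph{lens} $\{\alpha_n(t) < x < a(t), \ t_1 < t < t_2\}$, whose two sides have slopes in $[0,1]$ and meet at $t_1$ and $t_2$. For $t_1 < t < t_2$, we have $H_n = h_0$ on the left side, the right side lies in $\fP$, and $H^* > h_0$ immediately to its right.
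\end{lem}

\begin{proof}
The set $\{H^* \le h_0 < H_n\}$ misses $\partial \fP$, where $H_n = H^*$. Both functions are nondecreasing in the directions $(0,-1)$ and $(1,1)$. So if the set contains an open horizontal segment, then it contains the open parallelogram with vertical and diagonal sides having that segment as a diagonal. Thus maximal horizontal segments neither merge nor split as $t$ varies, their ends move with speeds in $[0,1]$, and they disappear only by shrinking to a point. The last statement follows from maximality and monotonicity in $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{frozen}]
(1) By symmetry and monotonicity, it suffices to fix $u$ in a facet where $H^* \equiv h_0$, and to show that $H_n(u) \le h_0$ with high probability. Suppose otherwise.

Take rational data $(s_1, s_2, \ell, \varepsilon)$ as in Lemma \ref{bundle}, and a rational $x_1$ with $H^*(x_1,s_1) = h_0$. Consider the walks with labels above $n h_0$ that cross the horizontal section of $\mathsf{P}$ through $n(x_1,s_1)$ to the left of this point. There are $o(n)$ of them with high probability, since $H_n \to H^*$. By the Gibbs property, the probability that they satisfy the hypotheses of Lemma \ref{bundle} but not its conclusion tends to $0$. There are countably many choices of data. So along a subsequence we can select tilings with $H_n(u) > h_0$ and $H_n \to H^*$, for which each of these exceptional events occurs only finitely often.

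Consider the lens containing $u$. Its right side $a$ is determined by $H^*$, and along a further subsequence its left side converges to a curve $\alpha$. Let $I$ be the component of $\{\alpha < a\}$ containing the time of $u$, so that $a - \alpha$ vanishes at both ends of $I$. We have $H^* = h_0$ between the two curves, so $a$ is convex on $I$ by Proposition \ref{shape}(4). Therefore $\alpha$ is not concave on $I$.

Hence, near some $t' \in I$, there are arbitrarily short rational intervals $[s_1,s_2]$ on which $\alpha$ passes strictly to the left of its chord. Fix a rational $x_1 \in (\alpha(t'), a(t'))$ and such an interval. Choose $\ell$ and $\varepsilon$ so that the chord is strictly to the right of $\ell + 2\varepsilon$, while $\alpha$ passes strictly to the left of $\ell$. If the interval is short, the associated walks cannot reach $na$, so they remain in the dilated lens. In particular, no part of $\partial \mathsf{P}$ lies between them, and any obstacle on their right is beyond $n x_1$. They thus satisfy the hypotheses of Lemma \ref{bundle}. The leftmost of them is $n \alpha_n + \cO(1)$, which crosses $n \ell$. This is a contradiction.

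(2) By symmetry, suppose that the tangency location is the origin, that $H^* = 0$ there, that the tangent is vertical, and that $\fL$ is on its left. The lower arc $x = \gamma(t)$, $t < 0$, borders the interior $\mathfrak{F}$ of $\{H^* = 0\}$. The horns lie in $\fP$, as they contain no ray from the origin in a lattice direction. Let $a(t)$ be the right end of the horizontal segment of $\mathfrak{F}$ starting at $\gamma(t)$. If $a(t) < 0$ for all small $t < 0$, then $a$ is convex and nondecreasing with $\gamma < a < 0$, which contradicts $\gamma'(0) = 0$. So $H^*(0,t_1) = 0$ for some $t_1 < 0$, and by monotonicity the lower horn above time $t_1$ lies in $\mathfrak{F}$.

We claim that, for some fixed $t' \in (t_1,0)$, we have $H_n(0,t') \le 0$ with high probability. This holds by (1) if some such $(0,t')$ lies in $\mathfrak{F}$, and trivially if one lies in $\partial \fP$. Otherwise $\{0\} \times (t_1,0)$ bounds $\mathfrak{F}$ on the right. If then $H_n(0,t') > 0$, some lens contains $(-\varepsilon,0) \times \{t'\}$ and has $a = 0$ near $t'$. At earlier times $\alpha_n \le -\varepsilon$, and monotonicity gives $H^* = 0$ on the part of the lens where $x > -\varepsilon$. So, going back in time, $a$ is convex and nondecreasing as long as $a > -\varepsilon$, and hence stays equal to $0$. The lens never closes, which is impossible. This proves the claim.

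Thus $H_n(0,t) \le 0$ for $t \ge t'$. The third symmetry in \eqref{symmetry} exchanges the two horns, and gives $H_n(0,t) \ge 0$ for $t \le t''$, for some $t'' > 0$. Hence $H_n = 0 = H^*$ on $\{0\} \times [t',t'']$.
\end{proof}

\section{Test Functions and Comparison Estimates}
\label{Compare}

In this section we introduce test functions, and compare random height functions with their phases.

\subsection{Test Functions}

\begin{definition}
A \emph{test function} is a nowhere vanishing complex function on a lattice domain such that
\[
\phi(x,t+1) = \phi(x,t) + \phi(x-1,t),
\]
and such that all ratios $\mu(x,t) = \phi(x+1,t)/\phi(x,t)$ lie in $\mathbb{H}$, within hyperbolic distance $C \log n$ of $\ri$. Its \emph{phase} $\Theta$ is a branch of $\pi^{-1} \arg \phi$ whose increments in the directions $(1,0)$, $(0,-1)$ and $(1,1)$ lie in $(0,1)$. We call $\phi$ \emph{accurate} if
\begin{equation}
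\label{accurate}
\mu(x,t) = z(u) + o\big(y(u)\big), \qquad \mu(x+1,t) - \mu(x,t) = \cO\big(y(u)^2\big),
\end{equation}
uniformly over points $(x,t) = nu$ of its domain such that $u \in \fL$ is bounded away from the special points and $y(u) \ge n^{-1/3} \log n$.
\end{definition}

The following proposition is proved in Section \ref{Exist}.

\begin{prop}
\label{exist}
Let $E = n^{\delta}$ with $0 < \delta < 1/10$. Fix $u_* \in \overline{\fL}$ and a real affine function $\beta$ of $\zeta$. There are a neighborhood $\fU$ of $u_*$ and an accurate test function in each of the following cases.
\begin{enumerate}
\item If $u_* \in \fL$, it is defined on $n \fU$.
\item If $u_*$ is regular and $z_* > 0$, it is defined on the liquid part of $n \fU$ where $y \ge n^{-1/3} \log n$.
\item Suppose that $u_* \in \partial \fL$, that $0 \le z_* < \infty$, that $d\beta/dz > 0$ along $\partial \fL$ at $u_*$, and that $c_* > 0$ if $u_*$ is special. Then it is defined on $n \fU$, except that at a tangency location we keep only the points on the liquid side of the tangent line, at distance at least $C$ from it.
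\end{enumerate}
Its phase is $\Theta(nu) = n H^*(u) + E \beta_n(u)$, where $\beta_n$ is uniformly bounded and $\beta_n(u_n) \to \beta(u)$ whenever $u_n \to u \in \overline{\fL}$. At a tangency location, $\beta_n \to \beta(u_*)$ uniformly on lattice points at bounded distance from the tangent line.
\end{prop}

A \emph{corridor} is a set $\sD = \{(x,t) : \mathsf{t}_1 \le t \le \mathsf{t}_2, \ \mathsf{f}(t) \le x \le \mathsf{g}(t)\}$, whose \emph{walls} $\mathsf{f}$ and $\mathsf{g}$ are Bernoulli walks.

\begin{prop}
\label{comparison}
Let $u_1$ be a point of $\fL$, or a regular point with $z(u_1) > 0$. Let $(u_1,u_2] \subset \fL$ be a horizontal segment, and let $\sD \subset \mathsf{P}$ be a corridor with $\dist(n u_2, \sD) \ge cn$. Let $\phi$ be an accurate test function, defined within distance $2$ of $\sD$, whose phase varies by at most $M \ge \log^4 n$ along each wall. Then there is a neighborhood of $u_1$ such that
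\[
\mathbb{P} \Big[ \max_{\partial \sD} \pm(\sH - \Theta) \le m \ \text{ and } \ \pm\big(\sH(v) - \Theta(v)\big) > m + CM \Big] \le e^{-\log^2 n}
\]
for either sign, any $m \in \mathbb{R}$, and any vertex $v \in \sD$ for which $v/n \in \fL$ lies in that neighborhood and $y(v/n) \ge n^{-1/3} \log^2 n$.
\end{prop}

The rest of this section proves Proposition \ref{comparison}. The map $\phi(x,t) \mapsto \overline{\phi(t-x,t)}$ preserves test functions and realizes the second symmetry in \eqref{symmetry}, so we only treat the sign $+$. Write $v = (x_v,s)$. Multiplying $\phi$ by a constant, we assume that the maximum of $\Theta$ on the left wall is $0$. Let $N$ be the integer part of its minimum on the right wall, and let $\overline{\Theta}$ be $\Theta$ truncated to $[0,N]$. We assume that $N \ge 3$ and $\dist(v, \partial \sD) \ge 3$, since the claim is otherwise trivial.

\subsection{A Generating Polynomial}

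Call $(x,t) \in \sD$ a \emph{site} if $x < \mathsf{g}(t)$. Let $J_i = (i-1,i)$ for $1 < i < N$, and let $J_1 = (-\infty,1)$ and $J_N = (N-1,\infty)$. In the first and last rows, \emph{block $i$} consists of the sites for which $(\Theta(x,t), \Theta(x+1,t))$ meets $J_i$. Each block has at least two sites, and consecutive blocks share at most one.

A \emph{configuration} is a family of $N$ non-intersecting Bernoulli walks on the sites, the $i$-th of which starts and ends in block $i$. Its height function $\sG$, taken to vanish on the left wall, is $\Theta + \cO(M)$ on $\partial \sD$. By Lemma \ref{monotone}, it suffices to prove for a uniformly random configuration that
\begin{equation}
\label{goal}
\mathbb{P} \big[ \sG(v) > \Theta(v) + CM \big] \le e^{-\log^2 n}.
\end{equation}

Consider the following square linear system. Its unknowns are $\psi_1, \ldots, \psi_N$ and the values at the sites of a function $\psi$, which is zero elsewhere. Its equations, one for each site and one for each $i$, are
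\begin{equation}
\label{system}
\psi(x,\mathsf{t}_1) = \sum_{i \, : \, x \in \text{block } i} \psi_i, \qquad \psi(x,t+1) = \psi(x,t) + \psi(x-1,t), \qquad \sum_{x \in \text{block } i} \psi(x,\mathsf{t}_2) = 0.
\end{equation}
Multiply each term by its own positive weight. In the equations giving row $s+1$, also multiply each $\psi(x,s)$ with $x < x_v$ by $q$. By the Lindstr\"om--Gessel--Viennot lemma, the nonzero terms of the determinant correspond to configurations, and all have the same sign. So, up to sign, the determinant is the weighted sum $Z(q)$ of $q^{\sG(v)}$ over configurations. The weights serve only to avoid degeneracies.

\begin{lem}
\label{weights}
There are weights within $e^{-n^2}$ of $1$ such that each nonzero root $q$ of $Z$ is simple, and the system at $q$ has a solution all of whose entries have modulus between $e^{-n^C}$ and $e^{n^C}$.
\end{lem}

\begin{proof}
We first check that every nonzero matrix entry occurs in some term of the determinant. This means that every step, start and end is used by some configuration, and that every site is avoided by some configuration. For $\sigma \in (0,1)$, the truncation $\sG_{\sigma}$ of $\lfloor \Theta + \sigma \rfloor$ to $[0,N]$ is a configuration, whose walks are level lines of $\Theta$. As the increments of $\Theta$ lie in $(0,1)$, each site is avoided for some $\sigma$, and each step is used by the level lines in a nonempty open interval of levels. If that interval meets $(0,N)$, then some $\sG_{\sigma}$ uses the step. If it lies below $0$, replace the first walk of $\sG_{\sigma}$ by its minimum with any walk on the sites through that step. Levels above $N$, starts and ends are handled in the same way.

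The bipartite graph of the matrix is connected, so the matrix is fully indecomposable. Regard the weights as indeterminates. Then no cofactor vanishes identically, and the determinant is irreducible by a theorem of Frobenius \cite[Chapters 4 and 9]{BR}. Multiplying some weights by $q$ is an automorphism of the polynomial ring over $\mathbb{C}[q,q^{-1}]$, so $Z$ is irreducible in that ring. It divides no cofactor, as these have lower degree in the weights. After powers of $q$ are removed, the discriminant of $Z$ in $q$ and its resultants with the cofactors are therefore nonzero polynomials in the weights. Their product has degree at most $n^C$, so it is nonzero at some rational weights in the required range, with a common denominator at most $e^{2n^2}$.

For these weights the nonzero roots are simple, and a column of the adjugate is a solution with no zero entry. Its entries are algebraic numbers of degree and logarithmic height at most $n^C$. Liouville's inequality gives the stated bounds.
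\end{proof}

We use these weights from now on. They change probabilities by $\cO(e^{-n})$. We also recompute $\phi$ from its values on the first row and at the ends of the rows, using the weighted recursion without $q$. Since $|\phi|$ varies by a factor of at most $e^{Cn \log n}$ on $\sD$, this multiplies its values by $1 + \cO(e^{-n})$, which is negligible below.

\subsection{Sign Changes}

Fix a nonzero root $q$ and its solution $\psi$. Write row $s$ of $\psi$ as $(L,R)$, where $L$ consists of the entries with $x < x_v$. Let $\psi^-$ be the restriction of $\psi$ to the rows $t \le s$. Let $\psi^+$ equal $-(qL,R)$ on row $s$ and $-\psi$ above it. Both satisfy the same recursion as $\phi$. Let $h_{\min}$ be the least value of $\sG(v)$ over all configurations.

\begin{lem}
\label{signs}
The root $q$ is negative, so we may take $\psi$ real with $\psi_1 > 0$. Let $\nu^{\pm}(x,t)$ be the number of sign changes in row $t$ of $\psi^{\pm}$ up to $x$, and let $k(q)$ be the number of sign changes in $L$.
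\begin{enumerate}
\item Both $\nu^{\pm}$ are height functions, and $\psi^{\pm}$ has sign $(-1)^{\nu^{\pm}}$. On row $s$ we have $\nu^+ = \nu^- + \mathbf{1}_{x \ge x_v}$. Along $\partial \sD$ we have $\nu^{\pm} = \overline{\Theta} + \cO(1)$.
\item The map $q \mapsto k(q)$ is injective, and $k(q) \ge h_{\min} - C$.
\end{enumerate}
\end{lem}

\begin{proof}
For a sequence of nonzero complex numbers, let $\pi \cV$ be the sum of the angles, taken in $[0,\pi]$, between consecutive entries. For a real sequence, $\cV$ counts sign changes. Inserting a positive combination of two consecutive entries between them does not change $\cV$, nor does repeating an entry up to a positive factor. Deleting an entry does not increase $\cV$. Each row of $\psi$ arises from the previous one by these operations, starting from $(\psi_1, \ldots, \psi_N)$, for which $\cV \le N - 1$. The multiplication by $q$ adds at most $|\arg q|/\pi$, where $|\arg q| \le \pi$. In the last row, no block lies in an open half-plane bounded by a line through $0$, so $\cV \ge N$. Hence $q < 0$, and equality holds at every step.

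(1) Interleave row $t+1$ with row $t$, placing $\psi(x,t+1)$ between $\psi(x-1,t)$ and $\psi(x,t)$. The merged sequence has as many sign changes as either row. So both rows meet each of its runs of constant sign, and $\nu^{\pm}$ is the index of the run. This proves the first sentence. The second holds because the multiplication by $q$ adds a sign change. The third holds because the $\psi_i$ alternate, each block of the last row contains exactly one sign change, and every row has $N-1$ or $N$ sign changes.

(2) Let $q'$ be a root with $|q'| < |q|$, whose solution has row $s$ equal to $(L',R')$. Scale so that the last entries of $L$ and $L'$ are $1$. For generic $\lambda > 0$ and $j \in \mathbb{Z}$, set
\[
L_j = q^j L - \lambda q'^j L', \qquad R_j = q^j R - \lambda q'^j R'.
\]
Then $(L_j,R_j)$ is row $s$ of a nowhere vanishing solution of the lower part of \eqref{system}, and $(L_{j+1},R_j)$ is row $s$ of one of the upper part. So $\cV(L_j,R_j) \le N-1$ and $\cV(L_{j+1},R_j) \ge N$. It follows that $\cV(L_{j+1}) \ge \cV(L_j)$, with strict inequality if the last entries of $L_j$ and $L_{j+1}$ have the same sign. These entries are $(-1)^j (|q|^j - \lambda |q'|^j)$, so this happens for one $j$. Letting $j \to \pm \infty$ gives $k(q) > k(q')$.

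Finally, the function $\nu$ equal to $\nu^-$ below row $s$, and to $\nu^+ - \mathbf{1}_{\nu^+ > k(q)}$ above it, is a height function, since the two formulas agree on row $s$. For large $C$, the function $\min\{\sG_{1/2}, \nu + C\}$ agrees with $\sG_{1/2}$ along $\partial \sD$, so it is a configuration. Its value at $v$ is at most $k(q) + C$.
\end{proof}

\subsection{An Area Estimate}

Set $\Delta = \log^4 n$.

\begin{lem}
\label{large}
There is a constant $C_0$ such that $k(q) > \Theta(v) + C_0 M$ implies $\log |q| \ge c \log^3 n$.
\end{lem}

\begin{proof}
\emph{Step 1: The map $W$.} We work with $\psi^-$ and $\psi^+$ separately, omitting the superscripts. For $\mathsf{f}(t) < x < \mathsf{g}(t)$, define $W(x,t) \in \mathbb{C}$ by requiring $\psi = \Im(W(x,t) \phi)$ at the sites $(x-1,t)$ and $(x,t)$. By the recursion, this also holds at $(x,t+1)$. Since the increments of $\Theta$ lie in $(0,1)$, Lemma \ref{signs} gives a value $\theta(x,t)$ of $\arg W(x,t)$ such that
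\begin{equation}
\label{theta}
\pi \nu < \theta(x,t) + \pi \Theta < \pi \nu + \pi \qquad \text{at each of these three sites}.
\end{equation}
Adjacent vertices share a site, so their values of $\theta$ differ by less than $\pi$. Hence the extension of $W$ that is linear on faces omits $0$, and $\log W = A + \ri \theta$ extends continuously.

The vertices $(x,t)$, $(x,t+1)$ and $(x+1,t+1)$ all share a site, so $W$ maps their face into a line. Let $T$ be a face of the other kind. Let $W_1$, $W_2$, $W_3$ be the values at its vertices $(x,t)$, $(x+1,t)$, $(x+1,t+1)$. The differences $W_2 - W_1$, $W_3 - W_1$ and $W_2 - W_3$ are real multiples of $1/\phi$ at $(x,t)$, $(x,t+1)$ and $(x+1,t+1)$, respectively. Therefore
\begin{equation}
\label{linear}
W_3 = a W_1 + (1-a) W_2, \quad \text{where} \quad \arg a = -\arg \frac{\phi(x+1,t+1)}{\phi(x,t)}, \quad \arg(1-a) = \arg \frac{\phi(x,t)}{\phi(x,t+1)}.
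\end{equation}
In particular $\Im a < 0$, so $W$ preserves orientation and $dA \wedge d\theta \ge 0$ everywhere.

Where \eqref{accurate} applies, both angles in \eqref{linear} are of order $y$, and they are within $\cO(y^2)$ of those of $1/(1+\mu(x,t))$. Thus
\begin{equation}
\label{aestimate}
a = (1+z)^{-1} + \cO(y), \qquad |\Im a| \asymp y.
\end{equation}
Let $r_T$ and $\mathcal{S}_T$ be the diameter and the area of $\log W(T)$. We claim that there
\begin{equation}
\label{area}
\mathcal{S}_T \ge c y \min\{r_T^2, r_T\}.
\end{equation}
The triangle $W(T)$ has area of order $y (\diam W(T))^2$, which gives \eqref{area} when $r_T$ is bounded. For large $r_T$, halve $W(T)$ repeatedly about its point nearest to $0$. This can be done $c r_T$ times before the diameter falls below the distance to $0$, and each piece removed contributes at least $cy$ to $\mathcal{S}_T$.

We also record that $|A| \le n^C$. Indeed, each side of $W(T)$ lies on a line $\Im(W \phi) = \psi$, and Lemma \ref{weights} applies. Hence $\sum_T \mathcal{S}_T \le n^C$.

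\emph{Step 2: A random cut.} If $u_1$ is regular, write $\mathfrak{A}$ near it as $x = \gamma(t)$, set $y_0 = y(v/n)$, and let $\varsigma \in \{\pm 1\}$ be the sign of $x - \gamma(t)$ on $\fL$. If $u_1 \in \fL$, take $\gamma(t) = t/2$ and $y_0 = \varsigma = 1$. Fix a small $c_1 > 0$, and let $\lambda$ be a random variable with a Lipschitz density supported in $[1,2]$. Set
\[
b_j = \frac{\Delta}{y_0} + c_1 \Big( j y_0 + \frac{j^2}{n} \Big), \qquad X_j = \Big\lfloor x_v + \frac{3\Delta}{y_0} + n \gamma\Big(\frac{s-j}{n}\Big) - n \gamma\Big(\frac{s}{n}\Big) + \varsigma \lambda b_j \Big\rfloor.
\]
Let $J$ be an independent uniform integer in $[c_1 n, 2 c_1 n]$. The lattice path $\Gamma$ descends through the points $(X_j, s-j)$ for $0 \le j \le J$. It then runs horizontally to the abscissa of $n u_2$, where it is outside $\sD$.

Since $n y_0^2 \gg \Delta/y_0$, \eqref{sqrt} shows that $y \asymp y_j := y_0 + j/n$ at step $j$. On the horizontal part $y \asymp 1$. So \eqref{aestimate} and \eqref{area} apply along $\Gamma \cap \sD$. We also have
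\begin{equation}
\label{widths}
b_j y_j \ge \Delta, \qquad \sum_j \frac{y_j}{b_j} \le C \log n.
\end{equation}

At step $j$, the path can meet $\cO(b_j)$ faces $T$. Let $\rho_1$ and $\rho_2$ be the probabilities that it uses the diagonal and the vertical side of one of them. The argument of the floor in $X_j$ has a density that is $\cO(b_j^{-1})$, with Lipschitz constant $\cO(b_j^{-2})$. It decreases by $\gamma' + \cO(y_j)$ in one step, and this equals $a + \cO(y_j)$ by \eqref{sqrt} and \eqref{aestimate}. The step is diagonal when the fractional part is smaller than this decrease. Therefore
\begin{equation}
\label{flow}
\rho_1 + \rho_2 \le C b_j^{-1}, \qquad |(1-a) \rho_1 - a \rho_2| \le C y_j b_j^{-1}.
\end{equation}
Each horizontal edge is used with probability $\cO(n^{-1})$.

\emph{Step 3: Area controls integrals along the cut.} Let $I = [C_1 M, C_1 M + \Delta]$, and define $\chi$ by $\chi(-\infty) = 0$ and $\chi'(\theta) = (e^{-\dist(\theta,I)} - e^{-\Delta})_+$. Then $\chi(\infty) \asymp \Delta$. By \eqref{theta} and Lemma \ref{signs}, we have $\theta = \cO(M)$ near $\partial \sD$. So for large $C_1$, both $\chi(\theta)$ and $\chi(\theta + \pi)$ vanish there, and we extend them by $0$ outside $\sD$.

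On row $s$ between $x_v - 1$ and $X_0$, the functions $\nu^{\pm}$ are at least $k(q)$, while $\Theta$ increases by $\cO(y_0)$ per step. So there $\theta^{\pm} \ge \pi (k(q) - \Theta(v)) - C\Delta$. For large $C_0$, this segment therefore does not reach a wall, and $\chi(\theta^{\pm}) = \chi(\infty)$ on it.

For a face $T$ below row $s$, let $e_T$ be the value of $e^{-\dist(\theta,I)}$ at its top vertex, and set $\mathcal{B} = \sum_T e_T \mathcal{S}_T$. Let $F(\theta)$ be either $\chi'(\theta)$ or $\chi(\theta+\pi) - \chi(\theta)$, so that $|F| + |F'| \le C e_T$ on $T$. We claim that
\begin{equation}
\label{poincare}
\Big| \mathbb{E} \int_{\Gamma} F(\theta) \, d \log W \Big| \le C \sqrt{\mathcal{B} \log n} + \frac{C \mathcal{B}}{\Delta}.
\end{equation}

Consider a face $T$ at step $j$. If $r_T \le 1$, the integral from its top vertex to its $i$-th vertex is $F_3 \cdot (W_i/W_3 - 1) + \cO(e_T r_T^2)$, where $F_3$ is the value of $F(\theta)$ at the top vertex. By \eqref{linear},
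\[
\rho_1 (W_1 - W_3) + \rho_2 (W_2 - W_3) = \big( (1-a) \rho_1 - a \rho_2 \big) (W_1 - W_2).
\]
So by \eqref{flow}, $T$ contributes at most $C e_T b_j^{-1} (y_j r_T + r_T^2)$ to the expectation. If $r_T > 1$, it contributes at most $C e_T b_j^{-1} r_T$, since the logarithm of a side of $W(T)$ has length $\cO(r_T)$. By \eqref{area} and \eqref{widths}, both bounds are at most
\[
C e_T \big( b_j^{-1} \sqrt{y_j \mathcal{S}_T} + \Delta^{-1} \mathcal{S}_T \big).
\]
Similarly, the horizontal side of a face $T$ contributes at most $C e_T n^{-1} (\sqrt{\mathcal{S}_T} + \mathcal{S}_T)$. Summing, and using the Cauchy--Schwarz inequality with \eqref{widths}, proves \eqref{poincare}.

Since $\int_{\Gamma} \chi'(\theta) \, d\theta = -\chi(\infty)$, the imaginary part of \eqref{poincare} with $F = \chi'$ yields
\begin{equation}
\label{lower}
\mathcal{B} \ge c \Delta^2 / \log n.
\end{equation}

\emph{Step 4: The monodromy controls area.} On row $s$ we have
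\[
\log W^+ - \log W^- = \log |q| \quad \text{for } x \le x_v - 1, \qquad \log W^+ - \log W^- = \ri \pi \quad \text{for } x \ge x_v + 1.
\]
Let $\widetilde{\theta} = \theta^- + \pi$ in the part of the lower half that is to the right of $\Gamma$, and let $\widetilde{\theta} = \theta^{\pm}$ elsewhere. Apply Stokes' theorem to $-\chi(\widetilde{\theta}) \, dA$ in the upper half and in the two parts of the lower half. Nothing comes from $\partial \sD$. The terms on row $s$ cancel, except on $[x_v - 1, x_v + 1]$, where they sum to $\chi(\infty) \log |q|$. Hence
\[
\int \chi'(\widetilde{\theta}) \, dA \wedge d\theta = \chi(\infty) \log |q| \pm \int_{\Gamma} \big( \chi(\theta+\pi) - \chi(\theta) \big) \, dA,
\]
with a sign that does not depend on $\Gamma$. Since $dA \wedge d\theta \ge 0$, the left side is at least $c \mathcal{B} - e^{-\Delta} n^C$. Taking expectations and using \eqref{poincare}, we obtain
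\[
c \mathcal{B} \le \chi(\infty) \log |q| + C \sqrt{\mathcal{B} \log n} + C \Delta^{-1} \mathcal{B} + 1.
\]
By \eqref{lower}, the last three terms are $o(\mathcal{B})$. Thus $\log |q| \ge c \mathcal{B}/\Delta \ge c \Delta / \log n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{comparison}]
The nonzero roots of $Z$ are simple and negative. So $\sG(v) - h_{\min}$ has the law of a sum of independent Bernoulli variables, one of mean $(1+|q|)^{-1}$ for each such root $q$. By Lemma \ref{large}, those with $k(q) > \Theta(v) + C_0 M$ all vanish, except with probability $C n e^{-c \log^3 n}$. By Lemma \ref{signs}(2), there are at most $\Theta(v) + C_0 M - h_{\min} + C$ others; this number is nonnegative since $h_{\min} \le \sG_{1/2}(v)$. This proves \eqref{goal}.
\end{proof}

\section{Proof of the Concentration Estimate}
\label{Slide}

In this section we prove Theorem \ref{concentration}. Let $E = n^{\delta}$. Since $\delta$ is arbitrary, and by the half-turn, it suffices to show that $\sH \le n H^* + 2E^3$ with high probability, outside arbitrarily small fixed neighborhoods of the special points. Here and below, $\sH$ and $\Theta$ are evaluated at a lattice point $nu$, and macroscopic functions at $u$.

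\subsection{A Concave Weight}

Choose a low point beside each special point, and let $\mathfrak{E}$ be the set of these. We take each so close to its special point that it is the nearest element of $\mathfrak{E}$, in the coordinate $\zeta$. Since $z$ takes each of the values $0$, $-1$ and $\infty$ on $\partial \fL$, we have $|\mathfrak{E}| \ge 3$. Define
\[
\omega = \min_{e \in \mathfrak{E}} |\zeta - \zeta(e)|^2 - 2|\zeta|^2.
\]
Given $u_* \in \overline{\fL}$, let $e$ attain this minimum at $u_*$, and set $\beta = |\zeta - \zeta(e)|^2 - 2|\zeta|^2 + |\zeta - \zeta(u_*)|^2$. This is an affine function of $\zeta$, with
\begin{equation}
\label{touch}
\beta(u_*) = \omega(u_*), \qquad \beta - \omega \ge |\zeta - \zeta(u_*)|^2.
\end{equation}
If $u_* \in \partial \fL \setminus \mathfrak{E}$, then $\beta$ has nonzero derivative along the circle at $\zeta(u_*)$, and it increases away from $\zeta(e)$. At a special point, it thus increases toward the high side.

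\subsection{Local Barriers}

Proposition \ref{exist} provides a phase $\Theta = n H^* + E \beta_n$ near every $u_* \in \overline{\fL}$. We use its first case if $u_* \in \fL$, and its second if $u_* \in \mathfrak{E}$. At other boundary points we use the third. To do so, normalize $z_*$ as in Section \ref{Slopes}, changing the sign of $\beta$ whenever that of the height is changed. At a special point, $d\beta/dz$ then has the sign of $c_*$. The half-turn reverses both signs and preserves $z$, so we can make them positive. At a tangency location we do this twice, once for each adjacent arc. These symmetries may exchange upper and lower bounds, which is harmless since Proposition \ref{comparison} covers both. We state all inequalities in the original orientation.

We next build a corridor $\sD$ around $n u_*$, where $u_* = (x_*,t_*)$. Since $\Theta(x,t+1) < \Theta(x,t) < \Theta(x+1,t+1)$, from any point there is a Bernoulli walk along which $\Theta$ stays within $1$ of its initial value. For a small $R > 0$, let the walls be two such walks, started from $n(x_* \pm R, t_* - R/4)$ and run for time $nR/2$. In two cases we replace one of them by an \emph{exceptional} wall.
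\begin{enumerate}
\item At a tangency location, we use a lattice line parallel to the tangent, at bounded distance on its liquid side.
\item At a point of $\mathfrak{E}$, we start the wall on the facet side from a liquid point where $n(P - H^*) = E^2 + \cO(1)$. Then $n(P - H^*) = E^2 + \cO(E)$ along it.
\end{enumerate}
In all cases $\Theta$ varies by $o(E)$ on each wall.

By \eqref{touch}, there is $c_2 > 0$ such that $\beta - \omega \ge 4 c_2$ at distance at least $R/8$ from $u_*$. Let $\mathfrak{V}(u_*)$ be a small neighborhood of $u_*$ in $\overline{\fL}$ on which $\beta - \omega < c_2$. The tangent at a boundary point $u_*$ is not horizontal, and cusps point inward. So from each non-special $u_1 \in \mathfrak{V}(u_*)$, some horizontal ray stays in $\fL$ until it is well outside $n^{-1} \sD$. Hence Proposition \ref{comparison} applies at $u_1$, with $M = o(E)$. (Near a tangency location, we use the normalization belonging to the arc that contains $u_1$, or either one if $u_1 \in \fL$.)

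We make these choices at the special points first. We then let $\mathfrak{K}$ be $\overline{\fL}$ with an arbitrarily small open neighborhood of each special point $u_*$ removed, whose closure lies in $\mathfrak{V}(u_*)$. At each point of $\mathfrak{K}$ not yet covered, we take $R$ so small that the corridor is bounded away from the removed sets. By compactness, finitely many of the neighborhoods given by Proposition \ref{comparison} cover $\mathfrak{K}$. This leaves finitely many corridors.

\subsection{Proof of Theorem \ref{concentration}}

Near a regular point, $\sH - nP$ is monotone in a lattice direction transverse to $\mathfrak{A}$. It increases into $\fL$ at a high point, and into the facet at a low point. In the latter case, Proposition \ref{frozen} gives $\sH \le nP$ nearby, with high probability. Now let $u$ be near $\mathfrak{A}$ and bounded away from the special points, and suppose that $u \notin \fL$ or $y(u) < n^{-1/3} \log^2 n$. By \eqref{sqrt}, in both cases we obtain
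\begin{equation}
\label{extend}
(\sH - n H^*)(u) \le \max\{0, (\sH - n H^*)(u')\} + C \log^6 n,
\end{equation}
for some $u' \in \fL$ with $y(u') \ge n^{-1/3} \log^2 n$ and $|u - u'| \le C \dist(u,\fL) + o(1)$.

Fix $\varepsilon > 0$, small in terms of the finitely many corridors. We restrict to the event that \eqref{extend} holds, that $\sH \le nP$ near $\mathfrak{E}$, and that $\sH = n H^*$ on the tangent segments and at all points of the corridors at distance at least $\varepsilon n$ from $n \fL$. We also exclude the events in Proposition \ref{comparison} for all relevant $v$ and all integers $|m| \le Cn$. What remains has high probability, and the rest of the argument is deterministic.

Let $\mathscr{S}_m$ be the statement that $\sH \le n H^* + E \omega + m$ at all lattice points of $n \mathfrak{K}$. It holds for $m = Cn$. We claim that $\mathscr{S}_m$ implies $\mathscr{S}_{m-1}$ whenever $m \ge E^3$, which proves the theorem.

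Assume $\mathscr{S}_m$, and consider one of the corridors. We first check that
\begin{equation}
\label{boundary}
\sH - \Theta \le m - 3 c_2 E \qquad \text{on } \partial \sD.
\end{equation}
On an exceptional wall, and at distance at least $\varepsilon n$ from $n \fL$, we have $\sH - \Theta \le 2E^2$, which suffices. Any other point $u$ of $n^{-1} \partial \sD$ is at distance at least $R/4$ from $u_*$. By $\mathscr{S}_m$ and \eqref{extend}, there $\sH - n H^* \le m + E \omega(u') + o(E)$, for some $u' \in \mathfrak{K}$ within $C\varepsilon$ of $u$. For small $\varepsilon$, Proposition \ref{exist} gives $\Theta - n H^* \ge E(\beta(u') - c_2/2)$ at $u$. Since $\beta(u') - \omega(u') \ge 4 c_2$, this proves \eqref{boundary}.

Now consider a neighborhood in the cover of $\mathfrak{K}$ that belongs to this corridor. At its points in $\sD$ with $y \ge n^{-1/3} \log^2 n$, Proposition \ref{comparison} yields
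\[
\sH \le \Theta + m - 3 c_2 E + o(E) \le n H^* + E \omega + m - 2 c_2 E + o(E).
\]
By \eqref{extend} and the continuity of $\omega$, the same bound holds where $y$ is smaller. The only liquid points of the neighborhood outside $\sD$ lie beyond the exceptional wall at a point of $\mathfrak{E}$, and there $\sH \le nP \le n H^* + 2E^2$. Hence $\mathscr{S}_{m-1}$ holds. \qed

\section{Existence of Test Functions}
\label{Exist}

In this section we prove Proposition \ref{exist}. Let $g$ be a holomorphic function of $\zeta$ with $\Im g = \pi \beta$, and set $\varepsilon_n = E/n$. We may add any constant to the phase, by multiplying $\phi$ by a constant.

\subsection{Interior Points}

Let $u_* = (x_*,t_*) \in \fL$. Let $S_0(u)$ be a primitive of the form in Proposition \ref{shape}(1), with $\Im S_0 = \pi H^*$. For $t_1$ slightly smaller than $t_*$, the function $\xi(u) = x - (t-t_1)/(1+z)$ is holomorphic in $\zeta$ and nonreal. It is a local coordinate at $u_*$, since $\partial_x \xi$ is close to $1$. Set
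\[
B(\xi;u) = (t-t_1) \log(t-t_1) - (x-\xi) \log(x-\xi) - (t-t_1-x+\xi) \log(t-t_1-x+\xi).
\]
At $\xi = \xi(u)$ we have $\partial_x B = \log z$ and $\partial_t B = \log(1+z^{-1})$. So $G = S_0(u) - B(\xi(u);u)$ satisfies $dG = -\partial_{\xi} B \, d\xi$. Thus $G$ is a holomorphic function of $\xi$, and $\xi(u)$ is a critical point of $B(\cdot\,;u) + G$. Differentiating the critical point equation in $x$ shows that it is nondegenerate, since $\partial_x \partial_{\xi} B \ne 0$. Define
\[
\phi(nu) = \int \binom{n(t-t_1)}{n(x-\xi)} e^{n G(\xi) + E g(\xi)} \, d\xi,
\]
over a fixed short segment through $\xi(u_*)$ in the direction of steepest descent. The binomial coefficient, defined by Gamma functions, satisfies Pascal's rule. Since $E = o(n^{1/2})$, Stirling's formula and the saddle point method give
\[
\phi(nu) = n^{-1} b(u) e^{n S_0(u) + E g(\xi(u))} (1 + o(1))
\]
uniformly near $u_*$, with $b$ continuous and nonzero. This proves the first case.

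\subsection{Contour Integrals at Boundary Points}

Now let $u_* \in \partial \fL$, and recall \eqref{action} and \eqref{order}. Let $D$ be a small closed upper half-disk centered at $z_*$. We then take $\fU$ and $\eta_0 > 0$ small in terms of $D$. In the third case of the proposition, fix $c_0 > 0$ with $\Im g' \ge 2 c_0$ on the real axis near $z_*$; in the second, set $c_0 = 0$. For $u \in \fU$ and $\tau \in \overline{\mathbb{H}}$ with $|\tau| < 2\eta_0$, set
\[
\Phi(\xi) = S(\xi;u) + \varepsilon_n g(\xi) + (\tau - \ri c_0 \varepsilon_n) \xi, \qquad \phi(nu) = \int_{\mathcal{C}} e^{n \Phi(\xi)} \, d\xi.
\]
Our test function is the one with $\tau = \ri c_0 \varepsilon_n$.

The contour $\mathcal{C}$ is fixed. In a real analytic coordinate centered at $z_*$, the function $S(\cdot\,;u_*)$ is a constant plus $c_*$ times a $(k+1)$-st power. Its \emph{valleys} are the rays on which this term is negative. If $k = 2$, or if $k = 3$ and $c_* > 0$, exactly two valleys lie in $\overline{\mathbb{H}}$. We let $\mathcal{C}$ join a point of one to a point of the other, both well outside $D$. If $k = 1$ and $c_* > 0$, there is one such valley, and $\mathcal{C}$ joins $0$ to a point of it. In this last case
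\[
\Phi'(\xi) = \kappa/\xi + \Psi(\xi), \qquad \kappa = x - t - w(0),
\]
with $\Psi$ holomorphic at $0$. The tangent line is $\kappa = 0$, and we assume that $u$ is on its liquid side $\kappa > 0$.

By \eqref{action}, $\phi$ satisfies Pascal's rule, and $\mu = \phi^{-1} \int_{\mathcal{C}} \xi e^{n\Phi} d\xi$. We study $\mu$ through the following device. Suppose that $p$ is a nonzero polynomial of degree at most $2$, with bounded coefficients, such that $\int_{\mathcal{C}} p e^{n\Phi} d\xi = 0$. Then
\[
U(\xi) = e^{-n\Phi(\xi)} \int^{\xi} p \, e^{n\Phi}
\]
is the same whichever end of $\mathcal{C}$ the integral starts from. It is holomorphic near $D$. When $k = 1$ this includes the point $0$, where $U$ vanishes. Moreover,
\begin{equation}
\label{ode}
U' + n \Phi' U = p \quad \text{on } D, \qquad U = \frac{p}{n \Phi'} + \cO(n^{-2}) \quad \text{on the semicircle of } D.
\end{equation}
Indeed, the closed sectors of opening $2\pi/(k+1)$ centered on our valleys cover $\overline{\mathbb{H}}$. So each point of the semicircle is joined to an outer end of $\mathcal{C}$ by a path, bounded away from $z_*$, along which $\Re S(\cdot\,;u_*)$ decreases at a rate bounded below. The same then holds for $\Re \Phi$, and two integrations by parts give \eqref{ode}. We may assume that all of this also holds for the half-disk of twice the radius.

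\begin{lem}
\label{local}
Let $z_c \in D$ be a zero of $\Phi'$ with $y_c = \Im z_c > 0$, and set
\[
\Lambda = n \min_{\xi \in D \cap \mathbb{R}} |\xi - z_c| \max \big\{ \Im \Phi'(\xi), |\Re \Phi'(\xi)| \big\}.
\]
If $\Lambda \ge C$, then $\phi \ne 0$, and $\big| \int_{\mathcal{C}} (\xi - z_c)^j e^{n\Phi} d\xi \big| \le C \Lambda^{-1} y_c^j |\phi|$ for $j = 1, 2$.
\end{lem}

\begin{proof}
Choose $p = p_1 (\xi - z_c)^j - p_0 y_c^j$ with $\int_{\mathcal{C}} p e^{n\Phi} = 0$ and $\max\{|p_0|,|p_1|\} = 1$. If $\phi = 0$, choose it with $p_1 = 0$. Then $|p| \le 2 |\xi - \overline{z}_c|^j$ on $D$. Let $V = U/(\xi - \overline{z}_c)^{j+1}$. On the semicircle, $|V| \le C/n \le C/\Lambda$. If instead $|V|$ is maximal at an interior point $\xi$ of the diameter, then $V'/V \in \ri \mathbb{R}_{\ge 0}$ there. So \eqref{ode} gives
\[
\Big| \frac{p}{U} \Big| = \Big| \frac{V'}{V} + n \Phi' + \frac{j+1}{\xi - \overline{z}_c} \Big| \ge \frac{\Lambda - 3}{|\xi - \overline{z}_c|}.
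\]
In either case $|V| \le C/\Lambda$ on $D$. Since $U'(z_c) = p(z_c) = -p_0 y_c^j$, Cauchy's estimate on the disk of radius $y_c$ about $z_c$ yields $|p_0| \le C/\Lambda$. Hence $|p_1| = 1$, and both claims follow.
\end{proof}

As $\mu(x+1,t) - \mu(x,t) = (\mu \phi)^{-1} \int_{\mathcal{C}} (\xi - \mu)^2 e^{n\Phi} d\xi$, we conclude for $\Lambda \ge C$ that
\begin{equation}
\label{mu}
|\mu - z_c| \le C \Lambda^{-1} y_c, \qquad |\mu(x+1,t) - \mu(x,t)| \le C y_c^2 / |\mu|.
\end{equation}
We also use the following observation. The increments of $\log \phi$ in the directions $(1,0)$ and $(1,1)$ are $\log \mu$ and $\log(1+\mu)$. The derivatives of the critical value $\Phi(z_c)$ in these directions are $\log z_c$ and $\log(1+z_c)$.

This already proves the second case of Proposition \ref{exist}. There $\varepsilon_n \ll y^2$, so $z_c = z(u) + \cO(\varepsilon_n/y)$, and $|\Re \Phi'| \ge c |\xi - z_c|^2$ on the real axis. Thus $\Lambda \ge c n y^3$, and \eqref{mu} gives \eqref{accurate}. Further, $|\mu - z_c| \le C/(n y^2)$, and $n y^2$ is comparable to the distance from $nu$ to $n \mathfrak{A}$. Sum the increments first at macroscopic depth, and then along a row toward $\mathfrak{A}$. Up to a constant, this gives
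\begin{equation}
\label{phase}
\pi \Theta = n \Im \Phi(z_c) + \cO(\log n),
\end{equation}
and the right side is $\pi (n H^* + E \beta + o(E))$.

\subsection{Crossing the Arctic Boundary}

We turn to the third case, in which
\begin{equation}
\label{positive}
\Im \Phi' \ge \Im \tau + c_0 \varepsilon_n \qquad \text{on the real axis}.
\end{equation}
Then $\Phi'$ has exactly one zero $z_c$ in $D$. Indeed, up to small errors, its argument increases by $k\pi$ along the semicircle. Along the diameter it stays in $(0,\pi)$, so it changes by $0$ if $k = 2$, and by $-\pi$ if $k = 3$. If $k = 1$, it changes by $0$ on each side of the pole, and by $\pi$ in passing above it. The total is $2\pi$ in each case.

\begin{lem}
\label{nonreal}
We have $\phi \ne 0$ and $\mu \notin \mathbb{R}$.
\end{lem}

\begin{proof}
Otherwise we can take $p$ real, of degree at most $1$, and of norm $1$. Doubling the radius of $D$ if necessary, we may assume that $|p| \ge c$ on the semicircle. By \eqref{ode}, $\arg U$ then increases along it by at most $(1-k)\pi$, up to a small error.

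On the diameter, let $\vartheta$ be a continuous determination of $\arg U$ modulo $\pi$, continued through the zeros of $U$. We claim that $\vartheta' < 0$ whenever $\vartheta \in \pi \mathbb{Z}$. If $U$ is real and nonzero, then \eqref{ode} gives $\vartheta' = -n \Im \Phi' < 0$. At a real zero $\xi_0$, write $U = U_0 (\xi - \xi_0)^j (1 + U_1 (\xi - \xi_0) + \cdots)$. The first two coefficients of \eqref{ode} show that $U_0$ is real, and that $\vartheta' = \Im U_1 = -n \Im \Phi'(\xi_0)/(j+1) < 0$. At the pole, the last expression is replaced by $-n \Im \Psi(0)/(j+1+n\kappa) < 0$. This proves the claim.

So $\vartheta$ never crosses $\pi \mathbb{Z}$ upward. Let $\Sigma$ be its increase along the diameter; then $\Sigma \le \pi$. On the other hand, the argument principle gives, up to a small error,
\[
\Sigma \ge (k-1)\pi + \pi \cdot \#\{\text{real zeros of } U\}.
\]
For $k = 3$ this is a contradiction. For $k = 1$, there is a zero at $0$, and $\vartheta(0) \in \pi \mathbb{Z}$ forces $\Sigma < 0$, which is again a contradiction. For $k = 2$, at both ends of the diameter $\Re \Phi'$ has the same sign and $\Im \Phi' \gg 1/n$. So by \eqref{ode}, both end values of $\vartheta$ are close to $\pi \mathbb{Z}$, and on the same side of the nearest multiple. An increase of nearly $\pi$ would then require an upward crossing.
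\end{proof}

\begin{proof}[Proof of the third case of Proposition \ref{exist}]
For $\tau = \ri \eta$, \eqref{positive} gives $\Lambda \ge n \eta y_c$. First take $\eta = \eta_0$. If $k \ge 2$, then $y_c \ge c$. If $k = 1$, then for small $\kappa$ the zero is
\begin{equation}
\label{small}
z_c = -\kappa/\Psi(0) + \cO(\kappa^2),
\end{equation}
since this point lies in $\mathbb{H}$. So $z_c/\kappa$ is smooth and $y_c \asymp \kappa$, and we restrict to $n \kappa \ge C$. In all cases \eqref{mu} gives $\mu = z_c + \cO(n^{-1}) \in \mathbb{H}$. Summing increments as before yields \eqref{phase} at $\tau = \ri \eta_0$. (When $k = 1$, the errors are $\cO(1/(n\kappa))$ along rows and $\cO(1/n)$ along diagonals.)

By Lemma \ref{nonreal} and continuity, both $\mu$ and $z_c$ are holomorphic maps from the half-disk of values of $\tau$ into $\mathbb{H}$. We claim that
\begin{equation}
\label{law}
|\mu - z_c| \le \frac{C}{n\eta} \qquad \text{at } \tau = \ri \eta, \text{ for all } 0 < \eta \le \eta_0.
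\end{equation}
This follows from \eqref{mu} if $n \eta y_c \ge C$. Otherwise there is $\eta_1 \in (\eta,\eta_0]$ at which $n \eta_1 y_c = C$. By the Schwarz--Pick lemma, as $\tau$ moves from $\ri \eta_1$ to $\ri \eta$, both $\mu$ and $z_c$ move a hyperbolic distance of at most $\log(\eta_1/\eta) + C$. They start with imaginary parts $\cO(1/(n\eta_1))$, so they move a Euclidean distance $\cO(1/(n\eta))$. This proves \eqref{law}.

Since $\partial_{\tau} \log \phi = n \mu$ and $\partial_{\tau} \Phi(z_c) = z_c$, integrating \eqref{law} from $\eta_0$ down to $c_0 \varepsilon_n$ proves \eqref{phase} at $\tau = \ri c_0 \varepsilon_n$. The Schwarz--Pick lemma also shows that $\mu$ is then within hyperbolic distance $C \log n$ of $\ri$. So $\phi$ is a test function. At the points relevant to \eqref{accurate}, we have $z_c = z(u) + \cO(\varepsilon_n/y)$. On the real axis near $\Re z(u)$ we have $|\Re \Phi'| \ge c |\xi - z_c|^2$ if $y$ is small, and otherwise we use \eqref{positive}. Thus $\Lambda \ge c \min\{n y^3, E\}$, and \eqref{mu} shows that $\phi$ is accurate.

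It remains to evaluate \eqref{phase}. For $0 < \varepsilon \le \varepsilon_n$, let $z_{\varepsilon}$ be the unique zero of $S' + \varepsilon g'$ in $D$. As $\varepsilon \to 0$, it tends to $z(u)$ if $u \in \fL$, and to a real critical point of $S$ otherwise. In a horn, both critical points have the sign of $z$ on the adjacent arc, since neither vanishes when $\kappa > 0$. So by Section \ref{Slopes} and Proposition \ref{frozen}, $\Im S(z_{\varepsilon};u)$ tends to $\pi H^*(u)$ in all cases. The derivative in $\varepsilon$ of the critical value of $S + \varepsilon g$ is $g(z_{\varepsilon})$. Viewing $\beta$ as a function of $z$, we obtain
\[
\beta_n(u) = \frac{1}{\varepsilon_n} \int_0^{\varepsilon_n} \beta(z_{\varepsilon}) \, d\varepsilon + o(1).
\]

This is bounded. If $u_n \to u \in \overline{\fL}$, then $z_{\varepsilon} \to z(u)$ uniformly in $\varepsilon \le \varepsilon_n$. Indeed, by uniqueness it suffices to find a zero in $\mathbb{H}$ near $z(u)$. One is given by Hurwitz's theorem if $u \in \fL$, and by the above count in a small half-disk about $z(u)$ if $u \in \partial \fL$. Hence $\beta_n(u_n) \to \beta(u)$. Finally, suppose that $k = 1$ and $\kappa = \cO(1/n)$. If $u_n \to u_*$, the last statement applies. If $u_n$ is bounded away from $u_*$, then $|\Psi(0)| \ge c$ and $\Im \Psi(0) \ge c \varepsilon$. So \eqref{small} lies in $\mathbb{H}$ for $\varepsilon \gg 1/n$, and there $z_{\varepsilon} \to 0$. In both cases $\beta_n(u_n) \to \beta(u_*)$.
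\end{proof}

\end{document}
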